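\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[Statistical stability for conservative systems]{Convergence of Lyapunov exponents and statistical stability for conservative systems and perturbed standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study volume preserving diffeomorphisms without assuming any invariant foliation or cone field. The map is perturbed once, by a $C^r$ small diffeomorphism drawn from an explicit probability measure, and the resulting deterministic system is iterated. We prove that its finite time Lyapunov exponents converge, on average, at a universal rate. It follows that the integrated exponents of every sufficiently smooth conservative diffeomorphism are stable under most small perturbations. If the map is ergodic with nonzero exponents, most perturbations have a physical measure close to the volume in total variation.

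We apply this to the standard map with a large parameter $K$. Most perturbations of size $\exp(-K^c)$ have a Bernoulli component of area at least $1-K^{-c}$, whose Lyapunov exponent is $\log(K/2)+O(K^{-c})$.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in smooth ergodic theory is to decide whether a chaotic system has a physical measure, and whether this measure survives a small deterministic change of the map. Galatolo and Lucena \cite{GL} solved it, with an explicit modulus of continuity, for Lorenz-like maps preserving a uniformly contracting foliation. They compare two systems at distance $\delta$ for a time of order $|\log\delta|$, and control later times by the speed of convergence to equilibrium. The theory now covers sectional-hyperbolic attracting sets \cite{Ar}, linear response for skew products \cite{AB}, and several classes of partially hyperbolic maps \cite{Ts,TZ,COSY}. All these works use an invariant foliation or cone field. Results without such a structure, as for the H\'enon maps in \cite{ACF}, rely on strong dissipation.

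For conservative maps without cones the main difficulty is cancellation. The expansion gained along a piece of orbit can be undone by the next piece, and this can happen at every time scale. In the $C^1$ topology it does happen: every non-Anosov area preserving diffeomorphism is a limit of maps with zero exponents \cite{Bo}. The model case is the standard map
\begin{equation}\label{std}
f_K(x,y)=(2x-y+K\sin x,\ x),\qquad (x,y)\in(\R/2\pi\mathbb Z)^2 .
\end{equation}
Chirikov \cite{Ch} predicted that, for large $K$, a ``stochastic sea'' fills almost all of the torus and has exponent close to $\log(K/2)$. Sinai conjectured that the entropy is positive (see \cite{Si}). Elliptic islands are abundant in this family \cite{Du}. Berger and Turaev \cite{BT} produced positive entropy by arbitrarily small $C^\infty$ perturbations inside islands, with no lower bound on the entropy or on the chaotic area. Exponents of order $\log K$ were obtained by Blumenthal, Xue and Young \cite{BXY} when independent noise is added at each step, and by Berger and Carrasco \cite{BC} when the map is driven by an Anosov system.

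In this work we control the cancellations for most deterministic perturbations of an arbitrary smooth conservative map $f$, in any dimension. We consider $g=f\circ h$, where $h$ is a volume preserving diffeomorphism of $C^r$ size $\eps$, chosen at random and then kept fixed. Our main estimate (Theorem \ref{rate}) plays the role that convergence to equilibrium has in \cite{GL}. It says that the integrated Lyapunov exponents of $g$ differ from those observed at time $2^s|\log\eps|$ by $O(1/s)$ on average. No hyperbolicity is assumed, and the constant depends on $f$ only through the logarithm of its $C^r$ norm and that of its inverse.

We draw two consequences. The first is Chirikov's picture for perturbed standard maps (Theorem \ref{sea}). For $\eps$ as small as $\exp(-K^c)$, with probability at least $1-K^{-c}$, the map $g$ has a Bernoulli component of area at least $1-K^{-c}$, with exponent $\log(K/2)+O(K^{-c})$. The second is statistical stability (Theorem \ref{stab}). For every $f$, the integrated exponents of $g$ converge in probability to those of $f$ as $\eps\to0$. If $f$ is ergodic with nonzero exponents, then with probability tending to one $g$ has a physical measure which is close to the volume in total variation.

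These statements concern most perturbations, of finite but arbitrarily high smoothness. We prove nothing about $f_K$ itself, our perturbations of it are not just changes of the potential, and we obtain no rate of mixing.

The proof rests on a dichotomy. At a point which the orbit does not closely approach again, the fixed perturbation acts like fresh noise, and no large cancellation occurs. On the other hand, we show that a typical orbit cannot return very close to a point without many visits to a larger ball. Hence a piece of orbit with no isolated point is very repetitive, and such pieces carry little expansion.

Several ingredients have precedents. Stability of exponents under independent noise is due to Ledrappier and Young \cite{LY}. Multiscale random expansions were used to imitate independence by Chulaevsky \cite{Chu}, for Schr\"odinger operators. Close returns of typical diffeomorphisms were studied by Kaloshin and Hunt \cite{KH}. We count repetitive orbits by data compression, in the spirit of \cite{OW}, and bound their expansion by Burguet's refinement \cite{Bu1,Bu2} of Yomdin's reparametrization lemma \cite{Yo}.

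\medskip
\noindent\textbf{Plan of the paper.}
\begin{itemize}
\item Section \ref{setting} defines the perturbations and recalls what we need from Pesin theory.
\item Section \ref{basic} estimates close returns, and cancellations at isolated points.
\item Section \ref{low} bounds the expansion along repetitive orbits.
\item Section \ref{conv} proves the \emph{rate of convergence} of the exponents.
\item Section \ref{appl} constructs the \emph{stochastic sea} of perturbed standard maps.
\item Section \ref{stability} proves \emph{statistical stability}.
\item The Appendix contains the reparametrization argument.
\end{itemize}

\section{Conservative maps and their perturbations}\label{setting}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, and let $m$ be its normalized volume. We fix an integer $r$ and put
\[
k=r+d+2,\qquad \kappa=k+2,\qquad p=\lceil 3\log_2\kappa\rceil+2 .
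\]
We always assume that
\begin{equation}\label{rlarge}
r-1\ge 8p^2(p+1).
\end{equation}
Since $p$ grows like $\log r$, this holds for all $r\ge r_0(d)$. The letters $C,c$ denote positive constants which may change from line to line. They depend only on $M$, on $r$ and on the choices made in the next subsection. In particular they do not depend on $f$ or $\eps$.

\subsection{The perturbations}

Fix a finite atlas in whose charts $m$ is Lebesgue measure. For every small dyadic number $\varrho$ choose at most $C\varrho^{-d}$ coordinate balls $B(o,\varrho)$ which cover $M$, and such that each $B(o,4\varrho)$ lies in a fixed compact part of its chart. We call these balls \emph{cells}, and list all of them as $Q_1,Q_2,\dots$ by nonincreasing radius.

To each affine divergence free vector field $Z$ on $\R^d$ we associate, linearly, a smooth divergence free field $\widehat Z$ which is supported in $B(0,4)$ and equals $Z$ on $B(0,3)$. To obtain it, cut off a primitive of the closed $(d-1)$-form defined by $Z$.

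Let $0<\eps\le\eps_0$, where $\eps_0$ is a small constant. For a cell $Q=B(o,\varrho)$ put $\alpha=\eps\varrho^k$. Let $\omega_Q=(v,X)$ belong to the product of the unit balls of $\R^d$ and of the traceless $d\times d$ matrices. We regard $v$ as a constant field and $X$ as a linear one. Define $\tau_Q$ as the time one map of $\alpha\varrho\widehat X((x-o)/\varrho)$ followed by the time one map of $\alpha\widehat v((x-o)/\varrho)$. It preserves $m$, it is the identity outside $B(o,4\varrho)$, and
\begin{equation}\label{affine}
\tau_Q(x)=o+e^{\alpha X}(x-o)+\alpha v\qquad\text{on }B(o,2\varrho).
\end{equation}
The $C^{r+1}$ norms of all the fields of radius $\varrho$ add up to at most $C\eps\varrho$. Therefore
\[
h_\omega=\lim_{n\to\infty}\tau_{Q_1}\circ\dots\circ\tau_{Q_n}
\]
exists in the $C^r$ topology and preserves $m$, and $h_\omega^{\pm1}$ are within $C\eps$ of the identity in $C^r$. Let $\mathbb P$ be the probability under which the $\omega_Q$ are independent and uniformly distributed, and let $\E$ be its expectation.

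Given a $C^r$ diffeomorphism $f$ preserving $m$, we set
\[
g=g_\omega=f\circ h_\omega .
\]
Let $L\ge2$ be such that $e^L$ bounds $\|Dg^{\pm1}\|$, and the derivatives of $g^{\pm1}$ up to order $r$ in the charts, for all $\omega$ and $\eps$.

For $x\in M$ and $\rho\le\eps_0$, let $Q(x,\rho)=B(o,\varrho)$ be the first cell containing $x$ with $c\rho\le\varrho<2c\rho$, where $c$ is a small constant. For this cell $\alpha\ge c\eps\rho^k$. Let $\bar g$ be the map obtained from $g$ by replacing $\omega_Q$ with $0$. The factors of $h_\omega$ listed after $\tau_Q$ move points by at most $C\eps\varrho^{k-d}$ in total. This gives the following properties.

\begin{description}
\item[P1] $g=\bar g$ near every point at distance at least $\rho$ from $x$.
\item[P2] $g=\Phi\circ\tau_Q\circ\Psi$, where $\Phi$ and $\Psi$ preserve $m$ and do not depend on $\omega_Q$. The norms $\|D\Phi^{\pm1}\|$ and $\|D\Psi^{\pm1}\|$ are at most $Ce^L$, and $\Psi(x)\in B(o,2\varrho)$.
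\end{description}

\subsection{Finite time exponents}

We write $x_i=g^i(x)$. For an interval of integers $I=[i,l)$ and $0\le j\le d$ put
\[
A_j(I)=\log\|{\textstyle\bigwedge^j}Dg^{l-i}(x_i)\|.
\]
This is subadditive in $I$ and concave in $j$, and $A_0=A_d=0$. In particular
\[
0\le A_j(I)\le jA_1(I)\le jL|I|.
\]
Define
\[
\Lambda_j(g,n)=\frac1n\int A_j[0,n)\,dm,\qquad \Lambda_j(g)=\lim_{n\to\infty}\Lambda_j(g,n)=\inf_n\Lambda_j(g,n).
\]
Then $\Lambda_j(g)$ is the integral of the sum of the $j$ largest Lyapunov exponents. For $d=2$, Pesin's formula says that $\Lambda_1(g)$ is the entropy of $m$.

\subsection{Facts from Pesin theory}

In Sections \ref{appl} and \ref{stability} we use the following results \cite{Pe,BP}. Let $F$ be a $C^r$ diffeomorphism preserving $m$, and let $Y$ be the set of points with no zero exponent.

\begin{description}
\item[H1] Up to a null set, $Y$ is a countable union of ergodic components of positive volume. If all powers of $F$ are ergodic on such a component, then $F$ is Bernoulli on it.
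\item[H2] Almost every $z\in Y$ has $C^2$ stable and unstable manifolds, and almost every point of $W^u(z)$ has the same forward Birkhoff averages as $z$. If the stable manifolds of a subset of $Y$ of positive volume cross a submanifold of complementary dimension transversally, the crossing points have positive volume in that submanifold.
\item[H3] Let $B$ be a set of points along whose orbits there is an invariant splitting $E^s\oplus E^u$, of fixed dimensions, such that for all $i\in\mathbb Z$ and $n\ge0$
\begin{gather*}
\|DF^n|E^s(F^ix)\|,\ \|DF^{-n}|E^u(F^ix)\|\le \ell e^{-\chi n+\eta|i|},\\
\angle\big(E^s(F^ix),E^u(F^ix)\big)\ge\ell^{-1}e^{-\eta|i|}.
\end{gather*}
Suppose that $\eta$ is small in terms of $\chi$ and of a $C^2$ bound for $F^{\pm1}$. Then there is $\delta>0$, depending only on $\chi,\eta,\ell$ and this bound, such that in any set of diameter $\delta$ almost all points of $B$ belong to one ergodic component.
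\end{description}

The normalized volume on an ergodic component of positive volume is a physical measure.

\section{Basic properties of the perturbed orbits}\label{basic}

In this section probabilities refer to the measure $\mathbb P\times m$ on pairs $(\omega,x)$. Since every $g_\omega$ preserves $m$, the pair $(\omega,x_i)$ has the same law for all $i$. We first show that the first return to a ball is not too close to its center.

\begin{lemma}\label{first}
Let $\rho\le\eps$ and $l\ge1$. The probability that
\[
\dist(x_0,x_l)<\rho^\kappa\quad\text{and}\quad\dist(x_0,x_i)\ge\rho/2\ \text{ for all }0<i<l
\]
is at most $C\rho$.
\end{lemma}

\begin{proof}
Fix $x_0$ and let $Q=Q(x_0,\rho/2)$. Fix all of $\omega$ except the vector $v$ of this cell. By P1, the event implies that $\bar g^{\,l-1}(g(x_0))\in B(x_0,\rho^\kappa)$. By P2 and \eqref{affine}, the law of $g(x_0)$ has density at most $C\alpha^{-d}$ with respect to $m$. The map $\bar g$ preserves $m$ and does not depend on $v$. Hence the probability is at most $C(\rho^\kappa/\alpha)^d$. This is at most $C\rho$, because $\alpha\ge c\rho^{k+1}$.
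\end{proof}

\begin{definition}
An index $i$ of an interval $I$ is \emph{$\rho$-isolated in $I$} if $\dist(x_i,x_l)\ge\rho$ for every other $l\in I$.
\end{definition}

\begin{corollary}[Close returns force many visits]\label{many}
Let $\rho_0\le\eps$ and $\rho_S=\rho_0^{\kappa^S}$. Outside an event of probability $CN^2\rho_0$, the following holds for every integer $S\ge0$. If $i$ is not $\rho_S$-isolated in $[0,N)$, then $x_l\in B(x_i,2\rho_0)$ for at least $2^S$ indices $l\in[0,N)$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{first} to all pairs of times and all radii $\rho_S$. Outside an event of the stated probability, whenever $0\le i<l<N$ and $\dist(x_i,x_l)<\rho_{S+1}$, there is $i'\in(i,l)$ with $\dist(x_i,x_{i'})<\rho_S/2$. Then also $\dist(x_{i'},x_l)<\rho_S$.

We claim that if $i<l$ and $\dist(x_i,x_l)<\rho_S$, then for at least $2^S$ times in $[i,l)$ the orbit is within $\frac12(\rho_0+\dots+\rho_{S-1})$ of $x_i$. For $S=0$ take the time $i$. To pass from $S$ to $S+1$, apply the claim to the disjoint intervals $[i,i')$ and $[i',l)$. The points found are at distance less than $2\rho_0$ from both $x_i$ and $x_l$, which proves the corollary.
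\end{proof}

The next lemma shows that $A_j$ is almost additive when an interval is cut at an isolated index.

\begin{lemma}[Cancellation at isolated points]\label{cancel}
There is a constant $C_1$ with the following property. Let $\rho\le\min(\eps,e^{-L})$, $0\le i<l$ and $1\le j<d$. The probability that $i$ is $\rho$-isolated in $[0,l)$ and
\[
A_j[0,l)<A_j[0,i)+A_j[i,l)-C_1|\log\rho|
\]
is at most $C\rho$.
\end{lemma}

\begin{proof}
We use $(\omega,x_i)$ as variables. Fix $x_i$, let $Q=Q(x_i,\rho)$, and fix all of $\omega$ except $\omega_Q=(v,X)$. Put $y=\tau_Q(\Psi x_i)$ and
\[
V={\textstyle\bigwedge^j}D(\Psi\circ\bar g^{\,i})(\bar g^{\,-i}x_i),\qquad U(y)={\textstyle\bigwedge^j}D(\bar g^{\,l-i-1}\circ\Phi)(y).
\]
The matrix $V$ does not depend on $\omega_Q$, and $U$ depends on it only through $y$. If $i$ is isolated, P1 allows us to replace $g$ with $\bar g$ at all other times in $[0,l)$. Hence
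\[
{\textstyle\bigwedge^j}Dg^l(x_0)=U(y)\,\big({\textstyle\bigwedge^j}e^{\alpha X}\big)\,V .
\]
By P2 we also have $\log\|V\|\ge A_j[0,i)-CL$ and $\log\|U(y)\|\ge A_j[i,l)-CL$.

Taking leading singular vectors of $V$ and $U(y)$, we find unit vectors $\xi$ and $\zeta(y)$ such that
\[
\|U(y)({\textstyle\bigwedge^j}T)V\|\ge\|U(y)\|\,\|V\|\,|P_y(T)|,\qquad P_y(T)=\langle\zeta(y),({\textstyle\bigwedge^j}T)\xi\rangle ,
\]
for every $d\times d$ matrix $T$. The polynomial $P_y$ is homogeneous of degree $j$. It is not zero, because every elementary matrix on $\bigwedge^j\R^d$ has the form $\bigwedge^jT$. By compactness of the unit spheres, its largest coefficient is at least $c$. So, by the Remez inequality, the set $\{|P_y|<\eta\}$ has Lebesgue measure at most $C\eta^{1/d}$ in a fixed ball of matrices.

If $X$ is uniform and $\theta$ is an independent uniform variable in $[0,1]$, the matrix $(1+\alpha\theta)e^{\alpha X}$ has density at most $C\alpha^{-d^2}$. By homogeneity, for each fixed $y$ the set of $X$ with $|P_y(e^{\alpha X})|<\eta$ has measure at most $C\alpha^{-d^2}\eta^{1/d}$. Given $X$, the point $y$ has density at most $C\alpha^{-d}$. Thus the probability that $|P_y(e^{\alpha X})|<\eta$ is at most $C\alpha^{-d^2-d}\eta^{1/d}$. Since $\alpha\ge c\rho^{k+1}$ and $L\le|\log\rho|$, it suffices to take for $\eta$ a large fixed power of $\rho$.
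\end{proof}

\section{Expansion along repetitive orbits}\label{low}

The estimates of this section hold for every $\omega$. If $t$ divides $n$, we measure the cancellation between the time scales $t$ and $n$ by
\[
\Delta(x)=\sum_{i=0}^{n/t-1}A_1[it,(i+1)t)-A_1[0,n)\ \ge0 .
\]
Note that
\begin{equation}\label{meanDelta}
\frac1n\int\Delta\,dm=\Lambda_1(g,t)-\Lambda_1(g,n).
\end{equation}

\begin{proposition}\label{repet}
There are constants $C_2,C_3$ with the following property. Let $t$ divide $n$, let $R\ge1$, and suppose that $4n\rho_0\le e^{-C_2Lt}$. Let $\Omega$ be the set of $x$ such that $\{x_0,\dots,x_{n-1}\}$ has no $4\rho_0$-separated subset with more than $R$ points. Then, outside a set of volume $\rho_0$, every $x\in\Omega$ satisfies
\[
A_1[0,n)\le\frac{\Delta(x)}{r-1}+C_3\Big(|\log\rho_0|+LR+\frac nt\log(Ln)\Big).
\]
\end{proposition}

The small factor $1/(r-1)$ is essential in the next section. It comes from the following lemma, whose proof is in the Appendix.

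\begin{lemma}\label{tube}
There is a constant $C_0$ with the following property. Let $t$ divide $n$, $\rho\le e^{-C_0Lt}$, $w>0$ and $z_0,\dots,z_{n-1}\in M$. The set of $x$ such that
\[
\dist(x_i,z_i)\le2\rho\ \text{ for }0\le i<n\quad\text{and}\quad A_1[0,n)\ge\frac{\Delta(x)}{r-1}+w
\]
has volume at most $(CLt)^{2n/t}e^{-w}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{repet}]
Take $C_2=C_0+1$ and $\rho=4n\rho_0e^{Lt}$, so that $\rho\le e^{-C_0Lt}$. Let $Z$ be a maximal $\rho$-separated subset of $M$. For $x\in\Omega$, call $i\in[0,n)$ \emph{new} if $\dist(x_i,x_l)\ge4\rho_0$ for all $0\le l<i$. There are at most $R$ new indices. We build a sequence $z_0,\dots,z_{n-1}$ by the following moves, starting at $i=0$.
\begin{enumerate}
\item If $i$ is new, choose $z_i\in Z$ within $\rho$ of $x_i$, and pass to $i+1$.
\item Otherwise choose $l<i$ with $\dist(x_i,x_l)<4\rho_0$. Set $z_{i+b}=z_{l+b}$ successively for $0\le b<t$, stopping if the index reaches $n$, and pass to $i+t$.
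\end{enumerate}
In the second case $\dist(x_{i+b},x_{l+b})\le4\rho_0e^{Lt}$. By induction on $i$,
\[
\dist(z_i,x_i)\le\rho+4i\rho_0e^{Lt}\le2\rho .
\]

Let us count the sequences which can arise. There are at most $C\rho^{-d}$ choices for $z_0$. A later move of the first kind has at most $Ce^{dL}$ outcomes, because $z_i$ is within $3e^L\rho$ of $g(z_{i-1})$. Moves of the second kind have at most $n$ outcomes each, and there are at most $n/t$ of them. Counting also the order of the moves, we get at most
\[
C\rho^{-d}(Ce^{dL})^R(2n)^{n/t}
\]
sequences. Apply Lemma \ref{tube} to each of them, with $w$ equal to the last term in the statement. If $C_3$ is large, the exceptional sets have total volume at most $\rho_0$.
\end{proof}

\section{Convergence of the Lyapunov exponents}\label{conv}

We can now state the main estimate.

\begin{theorem}[Rate of convergence]\label{rate}
Let $f$ be any $C^r$ diffeomorphism preserving $m$, let $0<\eps\le\eps_0$, and let $t_0\ge|\log\eps|$ be an integer. For every integer $s\ge1$:
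\begin{enumerate}
\item[a)] for $1\le j<d$,
\[
0\le\E\big[\Lambda_j(g,2^st_0)-\Lambda_j(g)\big]\le\frac{CL}s;
\]
\item[b)] with $n=2^st_0$ and $n'=2^{(p+1)s}t_0$,
\[
\E\big[\Lambda_1(g,n')-\Lambda_1(g)\big]\le\E\big[\Lambda_1(g,n)-\Lambda_1(g,n')\big]+CLs2^{-s}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Item b) is a finite time criterion for positive entropy. Up to a small error, the expansion lost after time $n'$ is at most the expansion lost between the times $n$ and $n'$.
\end{remark}

Put $D_j(s)=\E[\Lambda_j(g,2^st_0)-\Lambda_j(g)]$. By subadditivity and monotone convergence, $D_j(s)$ is at most $dL$ and decreases to $0$. Before proving the theorem, we compare two successive ranges of time scales.

\begin{proposition}\label{step}
For $s\ge1$ and $1\le j<d$,
\[
D_j((p+1)s)-D_j((p+2)s)\le\frac j{r-1}\big(D_1(s)-D_1(ps)\big)+CLs2^{-s}.
\]
\end{proposition}

\begin{proof}
Let $b=2^s$ and set
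\[
t=bt_0,\qquad n=b^pt_0,\qquad N=b^2n,\qquad S=3s,\qquad \rho_0=e^{-C_4Lt}.
\]
We have $t\ge|\log\eps|$ and $N\le t^{p+2}$. Hence, for a large constant $C_4$,
\[
\rho_0\le\min(\eps,e^{-L},N^{-3}),\qquad 4n\rho_0\le e^{-C_2Lt}.
\]
By the definition of $p$ we have $\kappa^S\le b^{p-2}$. Thus $\rho_S=\rho_0^{\kappa^S}$ satisfies
\begin{equation}\label{level}
|\log\rho_S|\le C_4Ln/b .
\end{equation}

Divide $[0,N)$ into \emph{blocks} of length $n$, and also into \emph{windows} of length $bn$. In each block which contains an index that is $\rho_S$-isolated in $[0,N)$, mark the first such index. Call the other blocks \emph{repetitive}.

We discard the exceptional event of Corollary \ref{many}, and those of Lemma \ref{cancel} for $\rho=\rho_S$ and all $0\le i<l\le N$. We also discard the event that some block starts in the exceptional set of Proposition \ref{repet} for $R=n/b$. The total probability discarded is at most $CN^2\rho_0\le C/N$.

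\emph{Repetitive blocks.} By Corollary \ref{many}, each point of a repetitive block is the center of an open ball of radius $2\rho_0$ which is visited at least $2^S$ times in $[0,N)$. So a $4\rho_0$-separated set of such points has at most $N/2^S=n/b$ elements. Moreover $t^{-1}\log(Ln)\le CLs/b$. Proposition \ref{repet} then gives
\begin{equation}\label{stale}
A_1(I)\le\frac{\Delta_I}{r-1}+CLns/b
\end{equation}
for every repetitive block $I$, where $\Delta_I$ is the value of $\Delta$ at the first point of $I$.

\emph{Cutting at the marked indices.} The marked indices divide $[0,N)$ into intervals $J$, which we call \emph{pieces}. A marked index is isolated in every subinterval of $[0,N)$ containing it. We apply Lemma \ref{cancel} at the marked indices one after the other, from the last to the first. There are at most $N/n$ of them, so \eqref{level} gives
\begin{equation}\label{pieces}
\sum_JA_j(J)\le A_j[0,N)+CLN/b .
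\end{equation}

\emph{Comparing windows and pieces.} For a window $W$ we have $A_j(W)\le\sum_JA_j(J\cap W)$. At most two pieces meet $W$ without being contained in it. For such a piece, $J\cap W$ consists of whole repetitive blocks and at most $2n$ further indices. Hence
\[
A_j(W)\le\sum_{J\subset W}A_j(J)+j\sum_{\substack{I\subset W\\ I\text{ repetitive}}}A_1(I)+4dLn .
\]
We sum over the $b$ windows and use \eqref{stale} and \eqref{pieces}. Since $A_j(J)\ge0$ for all pieces and $\Delta_I\ge0$ for all blocks, we obtain
\[
\frac1N\Big(\sum_WA_j(W)-A_j[0,N)\Big)\le\frac j{r-1}\cdot\frac1N\sum_{\text{all blocks }I}\Delta_I+CLs/b .
\]
On the discarded event the left side is at most $dL$. Integrating with respect to $\mathbb P\times m$ and using \eqref{meanDelta}, we get the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
We claim that
\begin{equation}\label{contr}
D_j((p+1)s)\le\frac j{2(p+1)}D_1(s)+CLs2^{-s}.
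\end{equation}
For $s\le p$ this holds if $C$ is large. Otherwise put $s_0=s$ and $s_{i+1}=s_i+\lfloor s_i/(p+1)\rfloor$. Then
\[
(p+1)s_{i+1}\le(p+2)s_i,\qquad s_{i+1}\ge\Big(1+\frac1{2p+2}\Big)s_i .
\]
The second inequality gives $s_{i+2p+2}\ge2s_i$, and therefore $s_{i+4p^2}\ge ps_i$. Since $D_j$ decreases to $0$, Proposition \ref{step} yields
\begin{align*}
D_j((p+1)s)&\le\sum_{i\ge0}\big(D_j((p+1)s_i)-D_j((p+2)s_i)\big)\\
&\le\frac j{r-1}\sum_{i\ge0}\big(D_1(s_i)-D_1(s_{i+4p^2})\big)+CLs2^{-s}\\
&\le\frac{4p^2j}{r-1}D_1(s)+CLs2^{-s}.
\end{align*}
Now \eqref{contr} follows from \eqref{rlarge}.

By \eqref{contr}, the numbers $u_i=(p+1)^iD_1((p+1)^i)$ satisfy $u_{i+1}\le u_i/2+CL$. So $u_i\le CL$, and by monotonicity $D_1(s)\le CL/s$. Another use of \eqref{contr} gives a) for all $j$. For b), take $j=1$ in \eqref{contr}, bound the coefficient by $1/2$, and subtract $\frac12D_1((p+1)s)$ from both sides.
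\end{proof}

\section{Application to the standard map}\label{appl}

Here $M=(\R/2\pi\mathbb Z)^2$ and $g=f_K\circ h_\omega$, where $f_K$ is given by \eqref{std}.

\begin{theorem}[The stochastic sea]\label{sea}
For every $r\ge r_0(2)$ there are $c>0$ and $K_0$ such that the following holds. Let $K\ge K_0$ and $\exp(-K^c)\le\eps\le K^{-4}$. Then, with probability at least $1-K^{-c}$:
\begin{enumerate}
\item[a)] the entropy of $g$ with respect to $m$ differs from $\log(K/2)$ by at most $K^{-c}$;
\item[b)] $g$ has an ergodic component of area at least $1-K^{-c}$, on which it is Bernoulli;
\item[c)] the positive exponent of this component differs from $\log(K/2)$ by at most $K^{-c}$.
\end{enumerate}
\end{theorem}

For $z=(x,y)$ put $a(z)=2+K\cos x$, so that $Df_K=\left(\begin{smallmatrix}a&-1\\1&0\end{smallmatrix}\right)$. For large $K$ we may take $L=C\log K$, and $g^{\pm1}$ are within $1/K$ of $f_K^{\pm1}$ in $C^2$. In particular $\|Dg\|\le|a|+2$. Since $\int\log|a|\,dm=\log(K/2)$ for $K\ge2$, we have
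\[
\Lambda_1(g,n)\le\bar\Lambda:=\int\log(|a|+2)\,dm=\log(K/2)+O(K^{-1}\log K).
\]

The proof of the theorem needs a deterministic lemma. That large exponents produce long invariant manifolds for the standard map was shown by Obata \cite{Ob}, following \cite{CP}. We give a direct proof of the version we need.

\begin{lemma}\label{giant}
Let $0<\gamma\le1/10$, let $K$ be large, and suppose that $\bar\Lambda-\Lambda_1(g)\le K^{-\gamma}$. Then $g$ has a Bernoulli component of area at least $1-CK^{-\gamma}$.
\end{lemma}

\begin{proof}
Put $e(z)=\|Dg|E^u(z)\|$ where the exponents are nonzero, and $e(z)=1$ elsewhere. Note that $e\ge1/(2K)$. The function $\log(|a|+2)-\log e$ is nonnegative, and its integral is at most $K^{-\gamma}$. Call $z$ \emph{good} if $e(z)\ge K^{0.9}$, and \emph{bad} otherwise. Since $m(|a|<2K^{0.9})\le CK^{-0.1}$, the bad points have area at most $CK^{-\gamma}$. By the maximal ergodic theorem, all $z$ outside a set of area $CK^{-\gamma}$ satisfy:
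\begin{enumerate}
\item for every $l\ge1$, at most $l/100$ of the points $g^{-1}z,\dots,g^{-l}z$ are bad;
\item the points $z,gz,\dots,g^8z$ are good.
\end{enumerate}

\emph{A short unstable arc at $z$.} Consider an arc through a point $z'$, of length $\ell\le K^{-4}$ on each side, whose tangents make an angle at most $\theta\le K^{-3}$ with $E^u(z')$. The first two derivatives of $g$ are bounded by $2K$. So $g$ multiplies lengths along the arc by at least $e(z')/2$. Since $Dg(z')$ preserves area, the tangents of the image make an angle at most
\begin{equation}\label{angle}
4\theta/e(z')^2+K^3\ell
\end{equation}
with $E^u(gz')$.

Put $e_i=e(g^{-i}z)$ and $\ell_l=K^{-7}\prod_{i=1}^l(2/e_i)$. Both $2/e_i$ and $8/e_i^3$ are at most $K^{-0.8}$ at a good point, and at most $K^4$ at a bad one. Hence (1) gives
\begin{equation}\label{prod}
\ell_l\prod_{i\in J}(4/e_i^2)\le K^{-7-l/2}\qquad\text{for every }J\subset\{1,\dots,l\}.
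\end{equation}
By H2 and recurrence, for almost every such $z$ there are a constant $C_z$ and arbitrarily large $n$ with the following property. The manifold $W^u(g^{-n}z)$ contains an arc through $g^{-n}z$, of length $\ell_n$ on each side, with $\theta\le C_z\ell_n$. We iterate this arc, keeping the length $\ell_i$ on each side of $g^{-i}z$. By \eqref{angle} and \eqref{prod}, if $n$ is large the angle is at every step at most
\[
C_zK^{-7-n/2}+K^3\sum_{l\ge1}K^{-7-l/2}\le K^{-3}.
\]
So the iteration can be continued up to $z$. It gives an arc of $W^u(z)$, of length $K^{-7}$ on each side, with $\theta\le K^{-3}$.

\emph{Long invariant manifolds.} By (1) the point $g^{-1}z$ is good, so $E^u(z)$ has slope at most $3K^{-0.9}$. The arc just found is therefore a graph over the $x$-axis with slope at most $1/2$. Within $K^{-0.2}$ of a good point we have $|a|\ge K^{0.9}/2$. There $g$ preserves such graphs and multiplies their horizontal extent by at least $K^{0.8}$. By (2), trimming the arc at each step, we find that $W^u(g^9z)$ contains such a graph over an interval of length $K^{0.2}$ in the universal cover.

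The flip $(x,y)\mapsto(y,x)$ conjugates $f_K^{-1}$ to $f_K$, and $\Lambda_1(g^{-1})=\Lambda_1(g)$. So the same argument gives long graphs over the $y$-axis inside stable manifolds. Two long graphs of different kinds cross transversally on the torus. We obtain a set $H$ of area at least $1-CK^{-\gamma}$ such that $W^u(z)$ crosses $W^s(z')$ transversally for all $z,z'\in H$.

\emph{Conclusion.} Let $q\ge1$. Suppose that two ergodic components of $g^q$ meet $H$ in positive area, and take a typical $z\in H$ in the first one. By H2, a subset of positive length of $W^u(z)$ has the forward averages of the second one, so the two components coincide. Thus $H$ lies, up to a null set, in one component of $g^q$. This component has area greater than $1/2$, so it is $g$-invariant and does not depend on $q$. By H1 it is Bernoulli.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sea}]
Where $|a|\ge\sqrt K$, the derivative $Dg$ preserves the cone $|v_2|\le|v_1|$ and multiplies $|v_1|$ by at least $|a|-2$ in it. The points which leave this region within $n$ steps have area at most $CnK^{-1/2}$. Using $A_1\ge0$ at these points, we get for every $\omega$
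\[
0\le\bar\Lambda-\Lambda_1(g,n)\le CnK^{-1/2}\log K\le K^{-1/5}\qquad\text{if }n\le K^{1/4}.
\]

Let $\gamma=1/(10(p+2))$ and $c=\gamma/2$. Let $s$ be the largest integer with $2^{(p+2)s}\le K^{1/4}$, and take $t_0=2^s$. Then $t_0\ge K^{5\gamma/2}/2\ge|\log\eps|$. Theorem \ref{rate} b) gives
\[
\E[\bar\Lambda-\Lambda_1(g)]\le2K^{-1/5}+CK^{-5\gamma/2}\log^2K\le K^{-2\gamma}.
\]
By Markov's inequality, $0\le\bar\Lambda-\Lambda_1(g)\le K^{-\gamma}$ with probability at least $1-K^{-\gamma}$. This proves a), and Lemma \ref{giant} proves b). The complement of the component contributes at most $CK^{-\gamma}\log K$ to $\Lambda_1(g)$, which proves c).
\end{proof}

\begin{remark}
The function $\Lambda_1$ is upper semicontinuous in the $C^1$ topology. So removing the lower bound on $\eps$ in Theorem \ref{sea} would prove item a) for $f_K$ itself. Our argument does not do this.
\end{remark}

\section{Statistical stability}\label{stability}

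We return to a general $M$. The map $f$ is now fixed and $\eps\to0$.

\begin{theorem}[Stability under most deterministic perturbations]\label{stab}
Let $f$ be a $C^r$ diffeomorphism preserving $m$, with $r\ge r_0(d)$.
\begin{enumerate}
\item[a)] For every $j$, $\Lambda_j(g)\to\Lambda_j(f)$ in probability as $\eps\to0$. In particular, on surfaces the entropy of $m$ converges in probability.
\item[b)] Suppose that $f$ is ergodic with no zero exponent, and let $\beta>0$. With probability tending to $1$ as $\eps\to0$, the map $g$ has an ergodic component of volume at least $1-\beta$ with no zero exponent. The corresponding physical measure $\mu_g$ satisfies $\|\mu_g-m\|_{TV}\le2\beta$.
\end{enumerate}
\end{theorem}

Maps satisfying the assumption of b) exist on every $M$ \cite{DP}. The proof is given after two lemmas. The first compares $f$ and $g$ for times of order $|\log\eps|$, by a simple case of the avalanche principle of \cite{GS}.

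Fix a small $c_f>0$ and put $t=\lfloor c_f|\log\eps|\rfloor$. During $2t$ steps, the orbits and derivatives of $f$ and $g$ starting from the same point differ by at most $\eps e^{CLt}$, while all singular values are at least $e^{-2Lt}$. We choose $c_f$ so small that, for $I\subset[0,2t)$, the values of $A_j(I)$ for $f$ and for $g$ differ by at most $C$.

\begin{lemma}\label{aval}
For each fixed integer $q\ge1$, $\Lambda_j(g,qt)\to\Lambda_j(f)$ as $\eps\to0$, uniformly in $\omega$.
\end{lemma}

\begin{proof}
The upper bound follows from $\Lambda_j(g,qt)\le\Lambda_j(g,t)\le\Lambda_j(f,t)+C/t$.

For the lower bound take any sequence of pairs $(\eps,\omega)$ with $\eps\to0$. Let $\lambda_1(x)\ge\dots\ge\lambda_d(x)$ be the exponents of $f$, and put $\varphi_j=\lambda_1+\dots+\lambda_j$. By the subadditive ergodic theorem and the $f$-invariance of $\varphi_j$, the functions
\[
A_j[0,t)/t,\qquad A_j[t,2t)/t,\qquad A_j[0,2t)/(2t),
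\]
computed for $g$, converge to $\varphi_j$ in measure. Their differences still tend to $0$ in measure after composition with $g^{it}$. By induction on $i$, the functions $A_j[it,(i+1)t)/t$ and $A_j[it,(i+2)t)/(2t)$ converge to $\varphi_j$ in measure for all $i<q$. Passing to a subsequence, we may assume that they converge almost everywhere.

Fix a point of convergence, and suppose that $\lambda_j(x)>\lambda_{j+1}(x)$. Let $B_i=\bigwedge^jDg^t(x_{it})$. The ratio of its second singular value to its first is $\exp(A_{j+1}+A_{j-1}-2A_j)$, evaluated on $[it,(i+1)t)$, and is exponentially small in $t$. So $B_i/\|B_i\|$ is exponentially close to a rank one matrix $u_iv_i^*$, where $u_i,v_i$ are unit vectors. Since $\|B_{i+1}B_i\|\ge e^{-o(t)}\|B_{i+1}\|\|B_i\|$, we get $|v_{i+1}^*u_i|\ge e^{-o(t)}$. Multiplying out,
\[
\|B_{q-1}\cdots B_0\|\ge e^{-o(t)}\prod_{i<q}\|B_i\|.
\]
Thus $\liminf A_j[0,qt)/(qt)\ge\varphi_j(x)$ for these $j$, and trivially for $j=0,d$. Between two consecutive such indices $\varphi_j(x)$ is affine in $j$, while $A_j$ is concave. So the inequality holds for all $j$, and Fatou's lemma finishes the proof.
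\end{proof}

The second lemma uses the idea that convergence of exponents gives uniform Pesin sets; compare \cite{BCS}.

\begin{lemma}\label{component}
Let $f$ be ergodic with no zero exponent. Let $g$ run through a sequence of $C^r$ diffeomorphisms preserving $m$, with $g\to f$ in $C^2$ and $\Lambda_j(g)\to\Lambda_j(f)$ for all $j$. Then $g$ has an ergodic component with no zero exponent whose volume tends to $1$.
\end{lemma}

\begin{proof}
The sums $\varphi_j$ of exponents of $f$ are now constant. Let $u$ be the number of positive exponents, and choose $\chi>0$ with $|\lambda_i|>2\chi$ for all $i$. Let $\varphi_j^g(x)$ be the corresponding sums for $g$.

For every $T$, the function $\varphi_j^g$ is at most the conditional expectation of $A_j[0,T)/T$ on the $g$-invariant sets. Hence
\[
\|(\varphi^g_j-\varphi_j)^+\|_{L^1}\le\|A_j[0,T)/T-\varphi_j\|_{L^1}.
\]
The right side is small if $T$ is large and $g$ is then close enough to $f$. Since the integrals converge, $\varphi_j^g\to\varphi_j$ in $L^1$. So the invariant set $Y$ where $g$ has $u$ positive and $d-u$ negative exponents has volume tending to $1$. Let $E^s\oplus E^u$ be the Oseledets splitting on $Y$.

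The function $\mathcal J=\log|\det(Dg^T|E^u)|$ is at most $A_u[0,T)$, and $\int_Y\mathcal J\,dm=T\int_Y\varphi_u^g\,dm$. Thus $\mathcal J/T$ is close to $\varphi_u$ in $L^1(Y)$. The logarithm of the smallest singular value of $Dg^T|E^u$ is at least $\mathcal J-A_{u-1}[0,T)$, and this function divided by $T$ is close to $\lambda_u$ in $L^1(Y)$. The same reasoning applies to $g^{-1}$ and $E^s$. Given $\beta>0$, we can therefore fix $T$ so that, far enough in the sequence,
\begin{equation}\label{goodT}
\|Dg^T|E^s\|\le e^{-\chi T},\qquad\|(Dg^T|E^u)^{-1}\|\le e^{-\chi T}
\end{equation}
on $Y$, outside a set of volume $\beta^2$.

Let $B$ be the set of $x\in Y$ such that, for all $n\ge1$, \eqref{goodT} fails at no more than $2\beta n$ of the points $g^{Ti}x$ with $-n\le i<n$. By the maximal ergodic theorem, eventually $m(B)\ge1-3\beta$. For $x\in B$, $i\in\mathbb Z$ and $n\ge0$, the norms of $Dg^n|E^s$, $(Dg^n|E^u)^{-1}$ and $Dg^{-n}|E^u$ at $g^ix$ are at most
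\[
e^{CLT}\exp\big(-\chi n+CL\beta(|i|+n)\big).
\]
If $\beta$ is small, there is then $n\le CL\chi^{-1}(T+\beta|i|)$ such that $Dg^n$ at least doubles lengths in $E^u(g^ix)$ and does not increase them in $E^s(g^ix)$. So the angle between these spaces is at least $e^{-Ln}$. For small $\beta$, H3 applies to $B$, with $\chi/2$ in place of $\chi$ and with a number $\delta$ independent of $g$.

Fix a finite partition of $M$ into sets of positive volume and diameter at most $\delta$. One of them, $P$, satisfies $m(B\cap P)\ge(1-3\beta)m(P)$. By H3, some ergodic component $\Omega_g\subset Y$ contains almost all of $B\cap P$. Along a subsequence, $P$ is fixed and the indicator of $\Omega_g$ converges weakly in $L^2$. The limit is $f$-invariant, because $g\to f$ uniformly, so it is constant. Its mean on $P$ is at least $1-3\beta$, and therefore $\lim m(\Omega_g)\ge1-3\beta$. This applies to every subsequence and every small $\beta$, which proves the lemma.
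\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Take $t_0=\lceil2/c_f\rceil t$, which is at least $|\log\eps|$ for small $\eps$. By Theorem \ref{rate} a) and Lemma \ref{aval},
\[
\liminf_{\eps\to0}\E\,\Lambda_j(g)\ge\Lambda_j(f)-CL/s\qquad\text{for every }s .
\]
Also $\Lambda_j(g)\le\Lambda_j(g,t)\le\Lambda_j(f)+o(1)$ uniformly in $\omega$. These two facts give a). By Lemma \ref{component}, the conclusion of b) holds whenever $\eps$ and all the differences $|\Lambda_j(g)-\Lambda_j(f)|$ are small enough. So b) follows from a).
\end{proof}

\begin{remark}
Let $G:M\times M'\to M'$ be continuous and a uniform contraction of a compact fiber $M'$, as for the skew products of \cite{GL}. The map $(x,y)\mapsto(g(x),G(x,y))$ has an attracting invariant graph, which depends continuously on $g$ in the uniform norm. The lift of $\mu_g$ to this graph is a physical measure. So Theorem \ref{stab} b) gives statistical stability in probability for these systems with contracting fibers, without a Lasota-Yorke inequality on the base.
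\end{remark}

\section{Appendix: Proof of Lemma \ref{tube}}

We follow the reparametrization of curves in \cite{Bu1,Bu2}. Put $q=n/t$, and use normal coordinates at the points $z_{it}$, $0\le i<q$.

\subsection{Reduction to curves}

At each point of the set in the lemma, some coordinate vector $e$ satisfies $|Dg^n(x)e|\ge c\|Dg^n(x)\|$. Fix $e$ and a line parallel to it. By Fubini's theorem it is enough to bound the length of the set of such points on this line.

Let $a_i$ be the integer part of $\log\|Dg^t(x_{it})\|$, and let $b_i$ be that of
\[
\log\big(|Dg^{(i+1)t}(x)e|\,/\,|Dg^{it}(x)e|\big).
\]
Then $0\le a_i\le Lt$ and $-Lt-1\le b_i\le a_i$. So there are at most $(CLt)^{2q}$ possible sequences $(a_i,b_i)_{i<q}$. Fix one which occurs, and let $\Gamma$ be the corresponding subset of the line. At a point of $\Gamma$ we have
\[
\sum b_i\ge A_1[0,n)-Cq,\qquad\sum a_i\le A_1[0,n)+\Delta .
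\]
Hence
\begin{equation}\label{type}
\frac1{r-1}\sum(a_i-b_i)-\sum b_i\le-w+Cq .
\end{equation}

A curve $\sigma:[0,1]\to\R^d$ will be called \emph{straight} if $\|\sigma^{(l)}\|_\infty\le\frac1{10}\|\sigma'\|_\infty$ for $2\le l\le r$, and \emph{admissible} if moreover $\|\sigma'\|_\infty\le\rho$. Subarcs are always reparametrized affinely by $[0,1]$. A straight curve satisfies
\[
|\sigma'|\ge0.9\|\sigma'\|_\infty,\qquad|\sigma(\theta)-\sigma(\theta')|\ge0.8\|\sigma'\|_\infty|\theta-\theta'| .
\]
Its restriction to an interval of length at most $1/2$ is again straight.

We claim that, for each $i<q$, the set $\Gamma$ is covered up to finitely many points by at most
\[
C^{i+1}\exp\Big(\frac1{r-1}\sum_{l<i}(a_l-b_l)\Big)
\]
segments whose images under $g^{it}$ are admissible.

The claim implies the lemma. Indeed, take $i=q-1$. The images of the segments under $g^n$ have length at most $C\rho e^{Lt}\le1$. At the points of $\Gamma$, the map $g^n$ multiplies lengths along the line by at least $\exp\sum b_i$. By \eqref{type}, $\Gamma$ has length at most $C^qe^{-w}$. It remains to sum over the sequences $(a_i,b_i)$.

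\subsection{Proof of the claim}

The case $i=0$ is clear. Let $i<q-1$, and let $\sigma$ be one of the admissible curves at step $i$, meeting $g^{it}\Gamma$. Put $\ell=\|\sigma'\|_\infty$, let $F$ be the map $g^t$ in coordinates, and set $\tilde\sigma=F\circ\sigma$.

The derivatives of $F$ up to order $r$ are at most $e^{CLt}$. If $C_0$ is large, then $e^{CLt}\ell\le1$, and so $\|DF\|\le Ce^{a_i}$ along $\sigma$. By the chain rule,
\[
\|\tilde\sigma^{(r)}\|_\infty\le Ce^{a_i}\ell+Ce^{CLt}\ell^2\le Ce^{a_i}\ell .
\]
Put $\nu=e^{b_i}\ell$. At the parameters coming from $\Gamma$ we have $C_5^{-1}\nu\le|\tilde\sigma'|\le C_5\nu$, for a constant $C_5$.

Divide $[0,1]$ into at most $Ce^{(a_i-b_i)/(r-1)}$ intervals of equal length $h$, with
\[
h^{r-1}\|\tilde\sigma^{(r)}\|_\infty\le\nu/(4C_5).
\]
On each of them, let $P$ be the Taylor polynomial of $\tilde\sigma'$ of degree $r-2$ at an endpoint. Then
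\[
|(\tilde\sigma'-P)^{(l)}|\le\nu h^{-l}/(4C_5)\qquad\text{for }0\le l\le r-1 .
\]
So the parameters coming from $\Gamma$ lie in the set where $\nu/(2C_5)\le|P|\le2C_5\nu$. Since $|P|^2$ is a polynomial of degree less than $2r$, this set has at most $4r$ components.

Consider a component of length $h'>0$. Markov's inequality for polynomials gives $|P^{(l)}|\le C\nu(h')^{-l}$ on it. As $h'\le h$, on this component we have
\[
|\tilde\sigma'|\ge\nu/(4C_5),\qquad|\tilde\sigma^{(l+1)}|\le C\nu(h')^{-l}\quad\text{for }1\le l\le r-1 .
\]
Dividing it into a large constant number of equal parts, we obtain straight curves.

Finally, let $\sigma_1$ be one of these straight curves. The parameters for which it lies within $2\rho$ of $z_{(i+1)t}$ are contained in a subinterval of $[0,1]$ of length at most $5\rho/\|\sigma_1'\|_\infty$. Dividing this subinterval into ten equal parts gives admissible curves. Thus $\sigma$ is replaced by at most $Ce^{(a_i-b_i)/(r-1)}$ admissible curves at step $i+1$. This proves the claim. \qed

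\end{document}
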